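# Level Repulsion for a Shifted Random Symmetric Matrix

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $W$ be an $n\times n$ random symmetric matrix with i.i.d. subgaussian entries, which may be discrete. Let $M$ be any deterministic symmetric matrix with $\|M\|\le n^\gamma$. We prove that, for every $\beta<1/2$, a given interval of length $2\varepsilon$ contains $k$ eigenvalues of $M+W$ with probability at most $(n^{\omega}\varepsilon)^{k(k+1)/2}+\exp(-n^\beta)$, where $\omega=O(\gamma^2/(1-2\beta))$. The power of $\varepsilon$ is optimal for every $k$. This improves results of Nguyen and of Nguyen, Tao and Vu.

## 1. Introduction

### 1.1. Eigenvalues of Random Symmetric Matrices

For a real symmetric matrix $A$ with eigenvalues $\lambda_1\le\dots\le\lambda_n$, let $\mathcal N(A,E,\varepsilon)$ be the number of eigenvalues in $[E-\varepsilon,E+\varepsilon]$. In the Gaussian orthogonal ensemble (GOE), the probability that $\mathcal N\ge k$ vanishes like $\varepsilon^{k(k+1)/2}$, and the probability that $\lambda_{i+l}-\lambda_i\le\delta$ vanishes like $\delta^{l(l+3)/2}$. This phenomenon is called level repulsion. Bounds for $k=1$ and $k=2$ are known as Wegner and Minami estimates. Erdős, Schlein and Yau [5] proved the corresponding bounds for Hermitian matrices whose entries have smooth densities.

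For discrete entries, these probabilities depend on arithmetic once $\varepsilon$ is very small. Let $W$ be symmetric with i.i.d. centered subgaussian entries of unit variance. Vershynin [18] proved that
$$\mathbb P(\mathcal N(W,E,\varepsilon n^{-1/2})\ge1)\le C\varepsilon^{1/9}+2e^{-n^c}.$$
Campos, Jenssen, Michelen and Sahasrabudhe [2] obtained the optimal bound $C\varepsilon+e^{-cn}$ at $E=0$. Exact singularity and rank have recently been studied further in [10, 14].

Less is known for several eigenvalues. For the gaps $\lambda_{i+l}-\lambda_i$ with $l=1,2,3$, Nguyen, Tao and Vu [12] obtained the exponents $1,3,5$, while the GOE exponents are $2,5,9$. The gap estimate of [2] has an exponentially small error term and exponent $l$. To our knowledge, it has been open whether the GOE exponents hold for discrete entries at all polynomial scales, even for random sign matrices.

### 1.2. Smoothed Analysis

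In smoothed analysis one asks for the same estimates for $M+W$, where $M$ is arbitrary. Aizenman, Peled, Schenker, Shamis and Sodin [1] proved Wegner and Minami estimates for Gaussian $W$. Farrell and Vershynin [6] proved a Wegner estimate for entries with bounded density. For discrete noise, the closest results are the following.

**Theorem 1.1** (Nguyen [11]; Nguyen, Tao and Vu [12]). *For all $\gamma,p>0$ there is $q>0$ such that the following holds for large $n$. If $M$ is symmetric and $\|M\|\le n^\gamma$, then with probability at least $1-n^{-p}$ the smallest singular value and all eigenvalue gaps of $M+W$ exceed $n^{-q}$.*

This theorem gives neither the correct power of $\varepsilon$ nor superpolynomially small probabilities. For noise without symmetry, Dong [4] obtained both for the smallest singular value when $\|M\|\le n^\gamma$ with $\gamma<1$. His work followed [17] and [9]. We use his truncation idea to treat the symmetric problem, for every $\gamma$ and any number of eigenvalues.

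### 1.3. Main Result

Throughout, $\xi$ is a centered subgaussian real random variable of unit variance. The matrix $W$ is symmetric, and its entries above the diagonal are independent copies of $\xi$. Its diagonal is either zero or made of further independent copies of $\xi$.

**Theorem 1.2** (Level Repulsion). *There is an absolute constant $C_*$ with the following property. Let $\gamma\ge1$, $0<\beta<1/2$ and $\omega=C_*\gamma^2/(1-2\beta)$. Let $n\ge n_0(\xi,\gamma,\beta)$, and let $M$ be a deterministic real symmetric matrix with $\|M\|\le n^\gamma$. Then for all $E\in\mathbb R$, $\varepsilon\ge0$ and $k\ge1$,*
$$\mathbb P\big(\mathcal N(M+W,E,\varepsilon)\ge k\big)\le (n^{\omega}\varepsilon)^{k(k+1)/2}+\exp(-n^\beta).$$

**Corollary 1.3** (Eigenvalue Gaps). *Under the same assumptions, with a larger absolute constant $C_*$, the eigenvalues of $M+W$ satisfy, for all $l\ge1$ and $\delta\ge0$,*
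$$\mathbb P\big(\min_i(\lambda_{i+l}-\lambda_i)\le\delta\big)\le(n^\omega\delta)^{l(l+3)/2}+\exp(-n^\beta).$$

These results strengthen Theorem 1.1 in three ways. They have the GOE exponents, they reach stretched exponential scales and probabilities, and they cover every $k$. In particular, one can take $q=p+O(\gamma^2)$ in Theorem 1.1.

The power of $\varepsilon$ cannot be increased. Let all entries of $W$ be Gaussian, and let $M=\operatorname{diag}(0,\dots,0,n^2,\dots,n^2)$ with $k$ zeros. The Schur complement of $M+W$ on the first $k$ indices is a Gaussian symmetric matrix plus an independent term, which has norm at most $1$ with probability at least $1/2$. For $\varepsilon\le 1$, this Schur complement therefore has norm at most $\varepsilon$ with probability at least $(c_k\varepsilon)^{k(k+1)/2}$. In that case $\mathcal N(M+W,0,\varepsilon)\ge k$.

Also, $\omega$ must grow with $\gamma$. For random signs and $M=\operatorname{diag}(-1,n^\gamma,\dots,n^\gamma)$, the smallest singular value is at most $2n^{1-\gamma}$ with probability at least $1/3$. This adapts examples of Rudelson and of Tao and Vu; see [9, 17].

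We do not obtain the optimal power of $n$, and our error term is not exponentially small. Thus [2] remains stronger when $M=0$, $E=0$ and $k=1$.

### 1.4. Overview of the Argument

We first remove a few indices so that the remaining minor $B$ has a polynomially bounded inverse. The small eigenvalues of $M+W$ are then visible in a small Schur complement $Z$. We show that $Z$ behaves like a random matrix with polynomially bounded density. The exponent $k(k+1)/2$ is the codimension of the symmetric matrices of corank $k$.

After decoupling, as in [2, 3], the density bound reduces to an arithmetic statement: a solution of $Bv=b$ with large norm is far from the integer lattice. Here we use two ideas from [4]. Arithmetic structure is measured on a truncated part of the vector, a device that goes back to [18]. The vector is also split in two, so that the low-dimensional part can be given a very fine volumetric net at little cost.

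For $\gamma\ge1$, the least common denominator used in [4] need not be large. We therefore study all the *resonances* of a solution $x$, meaning the scales $\theta$ for which $\theta x$ is near the lattice. There are two steps.

1. Some window $[R,\,4n^{2\gamma}R]$ with $R\le n^{O(\gamma^2)}$ contains no resonance. Otherwise the set of resonances would grow faster than a net argument allows.
2. No resonance follows such a window, up to scale $\exp(2n^\beta)$. Indeed, a short truncation $x_J$ inherits the window, so the random vector $W_{IJ}x_J$ is smooth across it. The remaining coordinates $x_I$ are an affine function of this vector, so they are spread out modulo the lattice.

## 2. Notation

We write $\|\cdot\|$ for the Euclidean and operator norms, $\|\cdot\|_{\rm HS}$ for the Hilbert–Schmidt norm, and $\|\cdot\|_{\max}$ for the largest absolute value of an entry. Restrictions to sets of indices are written $x_J$ and $A_{IJ}$, and $A_I=A_{II}$. The symbol $|\cdot|$ also denotes cardinality and Lebesgue measure. We put $e(t)=e^{2\pi it}$ and $d_k=k(k+1)/2$.

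Constants $c,C>0$ depend only on $\xi$ and may change from line to line. We always assume that $n$ is large in terms of $\xi,\gamma,\beta$. The following parameters are fixed:
$$\kappa=\frac{1-2\beta}{8},\qquad L=2n^\gamma,\qquad m=\lceil n^{1-\beta}\rceil,\qquad D=\exp(2n^\beta),$$
$$K=n^\kappa,\qquad \alpha=n^{\beta+\kappa},\qquad a=K^2\alpha=n^{1/2-\kappa},\qquad r=\lfloor\gamma/\kappa\rfloor+1,\qquad \Gamma=4r\gamma+1.$$
They satisfy
$$D^m\le e^{4n},\qquad L^m=e^{o(n)},\qquad m\alpha^2/n\ge n^{\beta+2\kappa},\qquad \Gamma\le9\gamma^2/\kappa .$$
We use two standard facts. First, $\mathbb P(\|W\|>n)\le e^{-cn}$. Second, a ball of radius $\sqrt n$ in dimension at most $n$ can be covered by $C^n$ unit cubes.

## 3. Small Ball Probability

Let $\xi'$ be an independent copy of $\xi$. Fix $0<c_0<1<C_0$ such that the event $c_0\le|\xi-\xi'|\le C_0$ has probability $p_0>0$. Let $\eta$ have the law of $\xi-\xi'$ conditioned on this event. The next definition is a variant of one in [16].

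**Definition 3.1** (Distance to the Lattice). For $x\in\mathbb R^d$, put
$$N(x)=\big(\mathbb E\operatorname{dist}(\eta x,\mathbb Z^d)^2\big)^{1/2},\qquad \varphi_x(\theta)=\prod_{i=1}^d\mathbb E\,e(\theta x_i\xi).$$

The function $N$ is even and subadditive, and $N(x)\le C_0\|x\|$. Moreover $N(x)^2=\sum_iN(x_i)^2$, with each term at most $1/4$. Since $1-\cos2\pi t\ge8\operatorname{dist}(t,\mathbb Z)^2$, we have
$$|\varphi_x(\theta)|\le\exp\big(-4p_0N(\theta x)^2\big).\tag{3.1}$$

Fix a Schwartz function $f\ge0$ such that $f\ge1$ on $[-1,1]$ and $\hat f$ is supported in $[-1,1]$. Fourier inversion for a product of dilates of $f$ gives the following form of Esseen's inequality.

**Lemma 3.2** (Esseen's Inequality). *For a random vector $Z\in\mathbb R^d$, a point $z\in\mathbb R^d$ and $\rho>0$,*
$$\mathbb P(\|Z-z\|_{\max}\le\rho)\le(C\rho)^d\int_{[-1/\rho,1/\rho]^d}|\mathbb E\,e(\langle\theta,Z\rangle)|\,d\theta.$$

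**Lemma 3.3** (Concentration of the Norm; Theorem 2.1 and Corollary 2.4 in [15]). *Let $X$ have independent centered coordinates of unit variance and subgaussian norm at most $C$. For a fixed matrix $T\neq0$ and a fixed vector $y$, each of the events*
$$\|TX-y\|<\tfrac12\|T\|_{\rm HS},\qquad \|TX\|>2\|T\|_{\rm HS}$$
*has probability at most $2\exp(-c\|T\|_{\rm HS}^2/\|T\|^2)$.*

Symmetry leaves us only an off-diagonal block of independent entries. We therefore need a short truncation that retains the arithmetic of the whole vector.

**Lemma 3.4** (Choice of a Truncation). *For $x\in\mathbb R^n$ and a bounded measurable set $\Omega\subset\mathbb R$, there is $J\subset[n]$ with $|J|=m$ and*
$$\int_\Omega|\varphi_{x_J}(\theta)|\,d\theta\le\int_\Omega\exp\big(-c\,mN(\theta x)^2/n\big)\,d\theta.$$

*Proof.* Choose $J$ uniformly at random, and put $u_i=4p_0N(\theta x_i)^2\in[0,1]$. By (3.1) and Maclaurin's inequality,
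$$\mathbb E_J|\varphi_{x_J}(\theta)|\le\Big(\frac1n\sum_ie^{-u_i}\Big)^m\le\exp\Big(-\frac m{2n}\sum_iu_i\Big).$$
Integrate over $\Omega$, and take a set $J$ for which the integral is at most its mean. □

The next lemma turns Fourier decay in one window into smoothness between two scales. Low frequencies are unrestricted.

**Lemma 3.5** (Smoothness across a Window). *Let $\zeta$ be a real random variable with*
$$\mathbb E\zeta^2\le16D^2,\qquad \int_{L^{-2}\le|t|\le1}|\mathbb E\,e(t\zeta)|\,dt\le D^{-3}.$$
*Put $p(y)=\mathbb P(|\zeta-y|\le1/2)$, and let $p_j$ be the supremum of $p$ on $[jL^2,(j+1)L^2]$. Then $L^2\sum_{j\in\mathbb Z}p_j\le C$.*

*Proof.* Fix a smooth function $0\le\chi\le1$ that equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. We have
$$p(y)\le\mathbb Ef(\zeta-y)=\int\hat f(t)\,\mathbb E\,e(t(\zeta-y))\,dt.$$
Insert $1=\chi(L^2t)+(1-\chi(L^2t))$. The second part contributes at most $CD^{-3}$. The first contributes $\mathbb Ef_1(\zeta-y)$, where
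$$f_1(u)=L^{-2}\int\hat f(s/L^2)\chi(s)e(su/L^2)\,ds.$$
Two integrations by parts give $|f_1(u)|\le CL^{-2}(1+u^2/L^4)^{-1}$. Hence
$$p(y)\le CL^{-2}\,\mathbb E\big(1+(\zeta-y)^2/L^4\big)^{-1}+CD^{-3}.$$
Use this bound on the at most $3D^2/L^2$ intervals that meet $[-D^2,D^2]$. On the other intervals use Chebyshev's bound $p(y)\le64D^2/y^2$. Each group contributes at most $C$ to $L^2\sum p_j$. □

## 4. Decomposition of the Solutions

In Sections 4–6, $B=M+W$ with $\|M\|\le n^\gamma$, and $b\in\mathbb R^n$ is fixed. All estimates are uniform in $M$ and $b$. A *normalized solution* is a vector $x$ with $Bx=b$ and $1\le\|x\|\le2$.

**Definition 4.1** (Compressible Vectors and Resonances). A vector $x$ is *compressible* if fewer than $n^{1-\kappa}$ of its coordinates have absolute value at least $L^{-3/2}$. Otherwise it is *incompressible*. A number $\theta>0$ is a *resonance* of $x$ if $N(\theta x)\le2\alpha$. We also put
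$$T_x(R,h)=\{\theta\in[-R,R]:N(\theta x)\le h\}.$$

**Definition 4.2** (The Good Event). Let $t_0=m/(4\sqrt n)$. For a symmetric matrix $F$, put $\nu(F)=\sum_i t_0^2/(\lambda_i(F)^2+t_0^2)$. Let
$$\mathcal G=\{\|B\|\le L,\ \nu(B)\le m\}.$$

By interlacing, deleting one row and the corresponding column changes the number of eigenvalues in any interval by at most one. The superlevel sets of $t_0^2/(\lambda^2+t_0^2)$ are intervals, so this deletion also changes $\nu$ by at most one.

The proof below is the usual Schur complement bound for the density of eigenvalues; compare [5].

**Lemma 4.3** (Probability of the Good Event). *We have $\mathbb P(\mathcal G^c)\le\exp(-cn^{1-\beta})$.*

*Proof.* Only the condition on $\nu$ needs a proof. Let $B^{(j)}$ be the minor without index $j$, and let $X_j$ be the $j$th column without its diagonal entry. Put $P_j=t_0^2((B^{(j)})^2+t_0^2)^{-1}$. The Schur complement formula gives
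$$|(B-it_0)^{-1}_{jj}|\le \frac{t_0}{X_j^{\mathsf T}P_jX_j},\qquad\text{so}\qquad \nu(B)\le\sum_j\frac{t_0^2}{X_j^{\mathsf T}P_jX_j}.$$
Apply Lemma 3.3 with $T=P_j^{1/2}$, conditionally on $B^{(j)}$. Outside an event of probability $2ne^{-c(m-1)}$, every $j$ with $\operatorname{tr}P_j\ge m-1$ satisfies $X_j^{\mathsf T}P_jX_j\ge(m-1)/4$. If $\nu(B)>m$, then all $j$ have $\operatorname{tr}P_j\ge m-1$. This gives $\nu(B)\le4nt_0^2/(m-1)<m$, a contradiction. □

## 5. Compressible Solutions

**Lemma 5.1** (Exclusion of Compressible Solutions). *The probability that $\|B\|\le L$ and some normalized solution is compressible is at most $e^{-cn}$. Moreover, every incompressible vector $x$ satisfies*
$$\max_{0\le\theta\le L^2}N(\theta x)\ge a.\tag{5.1}$$

*Proof.* Let $x$ be a compressible normalized solution. Round its coordinates towards zero to multiples of $L^{-3/2}$. The resulting vector $z$ has support $J$ of size less than $n^{1-\kappa}$, and $\|x-z\|\le\sqrt nL^{-3/2}\le1/L$. Thus $\|z\|\ge1/2$ and $\|Bz-b\|\le1$. There are $e^{o(n)}$ possible vectors $z$.

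Fix one, and let $I=J^c$. The vector $(Bz-b)_I$ is a deterministic translate of $W_{IJ}z_J$, whose coordinates are independent with variance at least $1/4$. Lemma 3.3 gives $\mathbb P(\|Bz-b\|\le1)\le2e^{-cn}$. A union bound proves the first claim.

If $|x_i|\ge L^{-3/2}$, then $\eta\theta x_i$ runs through an interval of length at least $1$ as $\theta$ runs through $[0,L^2]$. So the average of $N(\theta x_i)^2$ over $\theta$ is at least $1/24$. For incompressible $x$, the average of $N(\theta x)^2$ is therefore at least $n^{1-\kappa}/24\ge a^2$. □

## 6. Incompressible Solutions

We first count vectors with many resonances. The proof uses the duality between level sets and coordinates from inverse Littlewood–Offord theory; see [7, 13].

**Lemma 6.1** (Nets for Vectors with Many Resonances). *Let $1\le\Lambda\le L^{4r+2}$ and $0<\Phi\le2\Lambda$. The set of $x\in[-2,2]^n$ with $|T_x(\Lambda,a)|\ge\Phi$ meets at most $(C\Lambda/\Phi)^n$ cubes of the grid $\Lambda^{-1}\mathbb Z^n$.*

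*Proof.* Fix such an $x$ and put $T=T_x(\Lambda,a)$. For $u\in\mathbb R$, let $h(u)$ be the average of $N(\theta u)^2$ over $\theta\in T$. We have $\cos2\pi t\ge1-20\operatorname{dist}(t,\mathbb Z)^2$. Hence $h(u)\le1/40$ implies $\mathbb E_\eta|\widehat{1_T}(\eta u)|^2\ge|T|^2/4$. By Plancherel's theorem,
$$|\{u:h(u)\le1/40\}|\le4/(c_0\Phi).$$

Choose $l=\lceil\log^2n\rceil$ independent uniform points $\theta_1,\dots,\theta_l\in T$, and put
$$\psi(u)=\Big(\frac1l\sum_jN(\theta_ju)^2\Big)^{1/2}.$$
If $h(u)>1/40$, Hoeffding's inequality gives $\mathbb P(\psi(u)\le1/10)\le e^{-cl}$. Since $\Phi$ is polynomially bounded, some choice of the points satisfies
$$|\{u\in[-3,3]:\psi(u)\le1/10\}|\le C/\Phi.\tag{6.1}$$
Every choice satisfies $\sum_i\psi(x_i)^2\le a^2$.

Round the points $\theta_j$ towards zero to multiples of $\delta=1/(200C_0)$, and let $\psi'$ be the corresponding function. It is $C_0\Lambda$-Lipschitz, and $|\psi-\psi'|\le0.015$ on $[-3,3]$. Put
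$$U=\{u\in[-2,2]:\psi'(u)\le1/20\}.$$
The $(\delta/\Lambda)$-neighborhood of $U$ lies in the set in (6.1). So $U$ meets at most $C\Lambda/\Phi$ grid intervals. If $x_i\notin U$, then $\psi(x_i)\ge1/30$, so at most $900a^2$ coordinates lie outside $U$.

The rounded points determine $U$, and they can be chosen in $(C\Lambda)^l=e^{o(n)}$ ways. The exceptional coordinates and their grid intervals can be chosen in at most $2^n(6\Lambda)^{900a^2}=2^ne^{o(n)}$ ways. Each remaining coordinate has at most $C\Lambda/\Phi$ possible intervals. □

**Lemma 6.2** (Growth of the Level Sets). *Outside an event of probability $e^{-n}$, if $\|B\|\le L$, then every normalized solution $x$ satisfies*
$$|T_x(LR,a)|\le (L\log n)\,|T_x(R,\alpha)|\qquad\text{for }R=L^2,L^3,\dots,L^{4r+1}.\tag{6.2}$$

*Proof.* Fix $R$. Note that $|T_x(R,\alpha)|\ge2$ whenever $\|x\|\le2$. A normalized solution violating (6.2) belongs to
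$$\mathcal X_\Phi=\Big\{x:\ \|x\|\le2,\ \ |T_x(LR,a)|\ge\Phi,\ \ |T_x(R,\alpha)|\le\frac{2\Phi}{L\log n}\Big\}$$
for some power of two $\Phi\in[L\log n,\,2LR]$. Fix $\Phi$, and put $q=\Phi/(LR\log n)\ge1/R$.

Choose one point of $\mathcal X_\Phi$ in each cube of the grid $(LR)^{-1}\mathbb Z^n$ that meets it. By Lemma 6.1, there are at most $(C/(q\log n))^n$ chosen points. If a solution lies in $\mathcal X_\Phi$ and $\|B\|\le L$, then some chosen point $z$ satisfies $\|Bz-b\|\le\sqrt n/R$.

Fix $z$. Lemma 3.4 gives a set $J$ of size $m$ with
$$\int_{-R}^R|\varphi_{z_J}(\theta)|\,d\theta\le|T_z(R,\alpha)|+2R\exp(-cn^{\beta+2\kappa})\le4qR.$$
Let $I=J^c$ and condition on $W_I$. Then $(Bz-b)_I$ is a fixed translate of $W_{IJ}z_J$. By Lemma 3.2, each of its independent coordinates falls in any given interval of length $1/R$ with probability at most $Cq$. Covering the ball by cubes, we obtain
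$$\mathbb P(\|Bz-b\|\le\sqrt n/R)\le C^nq^{n-m}\le C^nq^nR^m.$$
Since $R^m=e^{o(n)}$, the union over $z$ has probability at most $(C/\log n)^n$. Summing over $\Phi$ and $R$ completes the proof. □

The next lemma is deterministic.

**Lemma 6.3** (A Window without Resonances). *If $x$ satisfies (5.1) and (6.2), then $[L^j,L^{j+2}]$ contains no resonance of $x$ for some integer $2\le j\le4r-2$.*

*Proof.* Write $N(\theta)$ for $N(\theta x)$, and let $R$ be one of the values in (6.2). Call a set $\Sigma\subset T_x(LR/2,a/2)$ *$R$-separated* if any two distinct elements $\tau,\tau'$ satisfy $|\tau-\tau'|>2R$ or $N(\tau-\tau')>2\alpha$. The translates $\tau+T_x(R,\alpha)$ are then disjoint subsets of $T_x(LR,a)$. Thus (6.2) gives
$$|\Sigma|\le L\log n.\tag{6.3}$$

*Step 1: there are few gaps.* Call a resonance $\theta$ an *endpoint* if $(\theta,K\theta]$ contains no resonance. We claim that there are fewer than $r$ endpoints up to $R=L^{4r+1}$.

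Suppose that $\theta_1<\dots<\theta_r\le R$ are endpoints. Then $\theta_{i+1}>K\theta_i$. Consider the sums
$$\tau=\sum_{i=1}^r4k_i\theta_i,\qquad k_i\in\mathbb Z\cap[0,K/16].$$
They satisfy $\tau\le KR/2\le LR/2$ and $N(\tau)\le rK\alpha/2\le a/2$. Take two different coefficient vectors, and let $i$ be the largest index at which they differ. The corresponding sums satisfy $3\theta_i\le|\tau-\tau'|\le K\theta_i$, so $N(\tau-\tau')>2\alpha$. We have found an $R$-separated set of size at least $(K/16)^r$. Since $\kappa r>\gamma$, this contradicts (6.3).

*Step 2: gaps occur often.* We claim that, for each $R$ in (6.2), there is $\vartheta\in[R,LR]$ such that $(\vartheta,K\vartheta]$ contains no resonance.

Suppose not. Then $(y/K,y]$ contains a resonance for every $y\in[KR,LR]$. Starting from any $y\in[0,LR/4]$, subtract such resonances repeatedly until the remainder is less than $KR$. Each subtraction multiplies the remainder by at most $1-1/K$, so at most $\lceil K\log L\rceil$ are needed. The sum $\tau_y$ of the subtracted resonances satisfies
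$$y-KR<\tau_y\le y,\qquad N(\tau_y)\le2\alpha\lceil K\log L\rceil\le a/4.$$
By (5.1) and continuity, for each integer $0\le i\le K^2/12$ there is $\sigma_i\in[0,L^2]$ with $N(\sigma_i)=3\alpha i\le a/4$.

Consider the points $\tau_y+\sigma_i$, where $y$ runs over the multiples of $4KR$ in $[0,LR/4]$. They lie in $T_x(LR/2,a/2)$. Points with different $y$ are more than $2R$ apart. Points with the same $y$ and different $i$ have a difference on which $N\ge3\alpha$. This is an $R$-separated set of size at least
$$\frac L{16K}\cdot\frac{K^2}{12}>L\log n,$$
which contradicts (6.3).

*Step 3: conclusion.* Suppose that $[L^j,L^{j+2}]$ contains a resonance for each of the $r$ values $j=2,6,\dots,4r-2$. Take $\vartheta$ from Step 2 with $R=L^{j+2}$. The largest resonance not exceeding $\vartheta$ is an endpoint, and it lies in $[L^j,L^{j+3}]$. These $r$ intervals are disjoint, contradicting Step 1. □

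We now show that such a window is unlikely to be followed by a resonance.

**Lemma 6.4** (No Resonance after a Window). *With probability at most $e^{-n}$, the event $\mathcal G$ holds and there is a vector $w$ with*
$$Bw=b,\qquad\|w\|\le3D,\qquad N(w)\le3\alpha,\qquad N(tw)\ge\alpha\quad\text{for all }t\in[L^{-2},1].$$

*Proof.* Suppose that $\mathcal G$ holds and that $w$ exists.

*Step 1: a net for the truncated part.* Round $w$ to $w'\in(nL)^{-1}\mathbb Z^n$, so that $\|w-w'\|\le1/L$. Then $N(tw')\ge\alpha/2$ for $t\in[L^{-2},1]$. By Lemma 3.4, there is $J$ of size $m$ such that $z=w'_J$ satisfies
$$\|z\|\le4D,\qquad\int_{L^{-2}\le|t|\le1}|\varphi_z(t)|\,dt\le2\exp(-cn^{\beta+2\kappa})\le D^{-3}.\tag{6.4}$$
The number of pairs $(J,z)$ with $z\in(nL)^{-1}\mathbb Z^J$ satisfying (6.4) is at most $2^n(CnLD)^m\le C^n$.

Fix one such pair. Put $I=J^c$ and $\zeta=W_{IJ}z$, and condition on $F=B_I$. The coordinates of $\zeta$ are independent of each other and of $F$, and they satisfy the assumptions of Lemma 3.5. We need only consider matrices $F$ with $\|F\|\le L$ and $\nu(F)\le2m$, since $\mathcal G$ implies both bounds.

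*Step 2: solving for the remaining part.* Let $V$ be spanned by the eigenvectors of $F$ with eigenvalues in $(-t_0,t_0)$. Then $\dim V\le4m$. Let $F_+$ agree with $F$ on $V^\perp$ and act as multiplication by $L$ on $V$. We have
$$\|F_+\|\le L,\qquad\|F_+^{-1}\|_{\rm HS}^2\le\frac{4m}{t_0^2}+\frac{4m}{L^2}\le65n^\beta.\tag{6.5}$$
The vector $(F_+-F)w_I$ lies in $V$ and has norm at most $6LD$. This ball in $V$ has a $1$-net, depending only on $F$, of size at most $(CLD)^{4m}\le C^n$.

The equations indexed by $I$ read
$$Fw_I=b_I-M_{IJ}z-\zeta-B_{IJ}(w_J-z).$$
Hence, for some point $y$ of the net,
$$\|F_+w_I-(b'-\zeta)\|\le2,\qquad\text{where } b'=b_I-M_{IJ}z+y.$$
Since $N(w_I)\le3\alpha$, (6.5) gives
$$N\big(F_+^{-1}(b'-\zeta)\big)\le4\alpha.\tag{6.6}$$
It remains to bound the probability of (6.6) for fixed $F$ and $b'$.

*Step 3: smoothing.* Let $g$ be uniform on $[-1/2,1/2]^I$ and independent of $\zeta$. By (6.5) and Markov's inequality, $N(F_+^{-1}g)\le\alpha$ with probability at least $1/2$. Also, if $N(u)\le5\alpha$, then $\operatorname{dist}(\eta u,\mathbb Z^I)\le10\alpha$ with probability at least $3/4$ over $\eta$. So the probability of (6.6) is at most
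$$3\sup_{c_0\le|s|\le C_0}\mathbb P\Big(\operatorname{dist}\big(sF_+^{-1}(b'-\zeta-g),\mathbb Z^I\big)\le10\alpha\Big).\tag{6.7}$$
The density of $\zeta+g$ at a point $u$ is $\prod_ip(u_i)$, with $p$ as in Lemma 3.5. By that lemma, this density is at most $C^n$ times a mixture of uniform densities on cubes of side $L^2$.

Let $Q$ be one such cube. The parallelepiped $\mathcal P=sF_+^{-1}(b'-Q)$ contains the ball about its center of radius $c_0L/2\ge2\sqrt n$. The unit cubes centered at lattice points within distance $10\alpha$ of $\mathcal P$ therefore lie in the dilate of $\mathcal P$ by $2$ about its center. So there are at most $2^n|\mathcal P|$ such lattice points. A ball of radius $10\alpha$ in $\mathbb R^I$ has volume at most $(C\alpha/\sqrt n)^{n-m}$, and $\alpha/\sqrt n=n^{-3\kappa}$.

Thus (6.7) is at most $C^nn^{-3\kappa(n-m)}$. The union bounds over $y$ and $(J,z)$ cost a further factor $C^n$, and the result is less than $e^{-n}$. □

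**Theorem 6.5** (Large Solutions Are Far from the Lattice). *For every fixed $b$,*
$$\mathbb P\big(\mathcal G\text{ holds, and some }v\text{ satisfies }Bv=b,\ n^\Gamma\le\|v\|\le D,\ N(v)\le\alpha\big)\le e^{-cn}.$$

*Proof.* Given such a $v$, let $u$ be the power of two with $u\le\|v\|<2u$. There are $O(n^\beta)$ possibilities, so we may fix $u$. The vector $x=v/u$ is a normalized solution for the right-hand side $b/u$. It has the resonance $u$, and $u\ge n^\Gamma/2>L^{4r}$.

Outside the exceptional events of Lemmas 5.1 and 6.2, Lemma 6.3 gives a window $[L^j,L^{j+2}]$ without resonances, where $j+2\le4r$. Let $\theta_*\le u\le D$ be the first resonance after this window. Then $N(\theta_*x)=2\alpha$, and $N(\theta x)\ge2\alpha$ on $[\theta_*/L^2,\theta_*]$.

Put $w=\lceil\theta_*\rceil x$. Since $N(tx)\le2C_0$ for $|t|\le1$, the vector $w$ satisfies the conditions of Lemma 6.4 for the right-hand side $\lceil\theta_*\rceil b/u$. A union bound over the at most $D+1$ values of $\lceil\theta_*\rceil$ costs $(D+1)e^{-n}$. □

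## 7. Level Repulsion on the Whole Line

We begin with a reduction. Theorem 1.2 is trivial unless $\varepsilon\le1$. In that case, if $|E|>3n^\gamma$, an eigenvalue near $E$ forces $\|W\|>n$, which has probability at most $e^{-cn}$. Otherwise, replace $M$ by $M-E\cdot\mathrm{Id}$ and $\gamma$ by $\gamma+1$. We may thus assume that
$$E=0,\qquad\|M\|\le(n/2)^\gamma.$$
Theorem 6.5 then applies to every principal minor of $A=M+W$ of order at least $n/2$.

Put
$$\Theta_0=Ln^\Gamma,\qquad\tau=n^{-4}\Theta_0^{-1},\qquad H=2n/\tau.$$
For $S\subset[n]$, write
$$B=A_{S^c},\qquad X=A_{S^cS},\qquad Z=A_S-X^{\mathsf T}B^{-1}X,$$
where $Z$ is defined whenever $B$ is invertible. We choose $S$ by a version of the maximal volume principle [8].

**Lemma 7.1** (Choice of the Minor). *For every symmetric $A$, there is $S$ such that $B$ is invertible, $\|B^{-1}\|\le H$ and $\|Z\|_{\max}\le2\tau$. If also $\|A\|\le L$, $\varepsilon H\le1/2$ and $\mathcal N(A,0,\varepsilon)\ge k$, then $|S|\ge k$ and*
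$$\mathcal N(Z,0,\varepsilon')\ge k,\qquad\text{where }\varepsilon'=6H^2L^2\varepsilon.$$

*Proof.* Choose $S$ to maximize $\tau^{|S|}|\det A_{S^c}|$, the empty determinant being $1$. The maximum is positive. Compare $S$ with $S\setminus T$ for $T\subset S$, and with $S\cup T'$ for $T'\subset S^c$. The Schur and Jacobi determinant identities give
$$|\det Z_T|\le\tau^{|T|},\qquad|\det(B^{-1})_{T'}|\le\tau^{-|T'|}.$$
Taking sets of size one and two, we obtain $\|Z\|_{\max}\le2\tau$ and $\|B^{-1}\|_{\max}\le2/\tau$. The latter gives $\|B^{-1}\|\le H$.

Now take a $k$-dimensional subspace on which $\|Ax\|\le\varepsilon\|x\|$. We have
$$x_{S^c}=B^{-1}\big((Ax)_{S^c}-Xx_S\big),\qquad Zx_S=(Ax)_S-X^{\mathsf T}B^{-1}(Ax)_{S^c}.$$
On this subspace, the first identity gives $\|x\|\le2(1+HL)\|x_S\|$. The second then gives
$$\|Zx_S\|\le2(1+HL)^2\varepsilon\|x_S\|\le\varepsilon'\|x_S\|.$$
The map $x\mapsto x_S$ is injective on the subspace, so the min–max principle completes the proof. □

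For a fixed $S$, let $\mathcal G_S$ be the good event of Definition 4.2 for $B=A_{S^c}$, with $n'=n-|S|$ in place of $n$. Let $\mathcal H_S=\mathcal G_S\cap\{\|B^{-1}\|\le H\}$.

**Lemma 7.2** (Small Ball Probability for the Schur Complement). *Fix $S$ with $1\le s=|S|\le n^{1/3}$. For every symmetric matrix $Z_0$ and every $\rho\ge\exp(-n^\beta)$,*
$$\mathbb P\big(\mathcal H_S,\ \|Z-Z_0\|_{\max}\le\rho\big)\le(C\rho\Theta_0)^{d_s}+C^{d_s}\exp(-cn^{2\beta+2\kappa}).$$

*Proof.* Regard $Z$ as a vector in $\mathbb R^{d_s}$. A frequency $\theta\in\mathbb R^{d_s}$ corresponds to a symmetric matrix $\Theta$ with $\langle\theta,Z\rangle=\operatorname{tr}(\Theta Z)$; its off-diagonal entries are half those of $\theta$. Let $\phi_B(\theta)$ be the characteristic function of $Z$ conditionally on $B$. By Lemma 3.2, it suffices to show that
$$\mathbb E\big[1_{\mathcal H_S}|\phi_B(\theta)|^2\big]\le\exp(-cn^{2\beta+2\kappa})\qquad\text{for }\Theta_0\le\|\theta\|_{\max}\le1/\rho.\tag{7.1}$$

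Fix such a $\theta$. Some column $u$ of $\Theta$ satisfies $\Theta_0/2\le\|u\|\le n/\rho$. Let $\alpha'=(n')^{\beta+\kappa}$, and split $S^c=I\sqcup J$ with $|J|=\lfloor\alpha'^2\rfloor$. Write $X=X_1+X_2$, where the summands are supported on the rows $I$ and $J$ respectively. Let $X_2'$ be an independent copy of $X_2$, and put $Y=X_2-X_2'$.

The block $A_S$ is independent of $B$ and $X$, so it contributes a factor of modulus at most one to $\phi_B$. Applying Cauchy–Schwarz in $X_1$ cancels the terms quadratic in $X_1$ and gives
$$|\phi_B(\theta)|^2\le\mathbb E_Y\Big|\mathbb E_{X_1}e\big(2\operatorname{tr}(X_1^{\mathsf T}B^{-1}Y\Theta)\big)\Big|.$$
The inner expectation factors over the entries of $X_1$. Keep only the factors from the column corresponding to $u$, and use (3.1). We get
$$|\phi_B(\theta)|^2\le\mathbb E_Y\exp\big(-4p_0N(v_I)^2\big),\qquad v=B^{-1}b,\quad b=2Yu.\tag{7.2}$$

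The vector $b$ is independent of $B$. By Lemma 3.3, $\|u\|\le\|Yu\|\le n\|u\|$ outside an event of probability $4e^{-c\alpha'^2}$. For such $b$, on $\mathcal H_S$ we have
$$n^\Gamma\le\|v\|\le2n^2H/\rho\le\exp\big(2(n')^\beta\big).$$
Condition on $Y$ and apply Theorem 6.5 in dimension $n'$. The probability that $\mathcal H_S$ holds and $N(v)\le\alpha'$ is at most $e^{-cn}$. If $N(v)>\alpha'$, then
$$N(v_I)^2\ge\alpha'^2-|J|/4\ge\tfrac34\alpha'^2.$$
Substituting these estimates in (7.2) proves (7.1). □

*Proof of Theorem 1.2.* By the choice of the parameters,
$$\varepsilon'/\tau=24n^2L^2\tau^{-3}\varepsilon\le n^{\omega_0}\varepsilon$$
for some $\omega_0=O(\gamma^2/\kappa)$, with an absolute implied constant. We first assume that $\exp(-n^\beta)\le\varepsilon\le n^{-\omega_0}$. Then $\varepsilon'\le\tau$ and $\varepsilon H\le1/2$.

*Large sets $S$.* Fix $S$ of size $s$, and condition on everything except the off-diagonal entries of $A_S$. Since $\xi$ is not constant and $\tau\to0$, the event $\|Z\|_{\max}\le2\tau$ has probability at most $e^{-cs(s-1)}$. There are at most $n^s$ sets of size $s$. Hence, for $s_0=\lceil Cn^{\beta/2}\rceil$ with $C$ large, the set in Lemma 7.1 has size at most $s_0$ outside an event of probability $e^{-n^\beta}$.

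By Lemma 4.3 and a union bound, outside a further event of probability $e^{-n^\beta}$, we have $\|A\|\le L$ and $\mathcal G_S$ holds for all $S$ with $|S|\le s_0$. It remains to sum, over the sets $S$ with $k\le s=|S|\le s_0$, the probabilities of the events
$$\mathcal H_S\cap\{\|Z\|_{\max}\le2\tau,\ \mathcal N(Z,0,\varepsilon')\ge k\}.\tag{7.3}$$

*A net for matrices of corank $k$.* On (7.3), replace $k$ small eigenvalues of $Z$ by zero. This gives a symmetric matrix $Z_1$ with $\|Z-Z_1\|\le\varepsilon'$ and $\|Z_1\|_{\max}\le3\tau$.

Write $k$ independent kernel vectors of $Z_1$ as the columns of a matrix, and choose a $k\times k$ minor of maximal absolute value. By Cramer's rule, after permuting the indices, their span has a basis $\binom{\mathrm{Id}_k}{U}$ with $\|U\|_{\max}\le1$. Therefore
$$Z_1=\begin{pmatrix}U^{\mathsf T}Z'U&-U^{\mathsf T}Z'\\-Z'U&Z'\end{pmatrix},$$
where $Z'$ is symmetric of order $s-k$.

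Round the entries of $Z'$ towards zero to multiples of $\varepsilon'$, and those of $U$ to multiples of $\varepsilon'/\tau$. The resulting matrix $Z_0$ satisfies $\|Z-Z_0\|_{\max}\le8s^2\varepsilon'\le n\varepsilon'$. The number of rounded parameters is $d_{s-k}+k(s-k)=d_s-d_k$. So there are at most $2^s(7\tau/\varepsilon')^{d_s-d_k}$ possible matrices $Z_0$.

*The union bound.* Apply Lemma 7.2 with $\rho=n\varepsilon'$. The sum of the probabilities of (7.3) is at most
$$\sum_{s=k}^{s_0}(2n)^s\Big(\frac{7\tau}{\varepsilon'}\Big)^{d_s-d_k}\Big[(Cn\varepsilon'\Theta_0)^{d_s}+C^{d_s}\exp(-cn^{2\beta+2\kappa})\Big].$$
Since $\tau\Theta_0=n^{-4}$, the first terms contribute at most
$$(\varepsilon'/\tau)^{d_k}\sum_{s\ge1}(2n)^s(Cn^{-3})^{d_s}\le(n^{\omega_0}\varepsilon)^{d_k}.$$
Since $d_s\le Cn^\beta$ and $\tau/\varepsilon'\le\exp(n^\beta)$, the second terms contribute at most
$$\exp(Cn^{2\beta}-cn^{2\beta+2\kappa})\le e^{-n^\beta}.$$

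We have proved the bound $(n^{\omega_0}\varepsilon)^{d_k}+3e^{-n^\beta}$ in the stated range of $\varepsilon$. For larger $\varepsilon$ it is trivial. For smaller $\varepsilon$, monotonicity gives the bound $(n^{\omega_0}+3)e^{-n^\beta}$.

Finally, run the argument with $\beta'=(1+2\beta)/4>\beta$ in place of $\beta$. This absorbs the factors in front of the error term. Since $1-2\beta'=(1-2\beta)/2$, it changes $\omega_0$ only by an absolute factor. □

*Proof of Corollary 1.3.* By monotonicity, it suffices to treat $\exp(-2n^\beta)\le\delta\le1$ with the error term $\frac12e^{-n^\beta}$. Outside an event of probability $e^{-cn}$, the spectrum lies in $[-2n^\gamma,2n^\gamma]$. Every subinterval of length $\delta$ is contained in one of at most $7n^\gamma/\delta$ intervals $[E-\delta,E+\delta]$ with $E\in\delta\mathbb Z$.

Apply Theorem 1.2 to each of these intervals, with $k=l+1$ and with $\beta'=(1+2\beta)/4$. Let $\omega'$ be the corresponding exponent. The probability in question is at most
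$$7n^{\gamma+\omega'}(n^{\omega'}\delta)^{d_{l+1}-1}+7n^\gamma\delta^{-1}e^{-n^{\beta'}}+e^{-cn}.$$
The last two terms sum to at most $\frac12e^{-n^\beta}$. Since $d_{l+1}-1=l(l+3)/2\ge2$, the first term has the required form after increasing $C_*$. □

## References

[1] M. Aizenman, R. Peled, J. Schenker, M. Shamis and S. Sodin, *Matrix regularizing effects of Gaussian perturbations*, Commun. Contemp. Math. 19 (2017).

[2] M. Campos, M. Jenssen, M. Michelen and J. Sahasrabudhe, *The least singular value of a random symmetric matrix*, Forum Math. Pi 12 (2024).

[3] K. Costello, T. Tao and V. Vu, *Random symmetric matrices are almost surely nonsingular*, Duke Math. J. 135 (2006).

[4] X. Dong, *The smallest singular value of a shifted random matrix*, arXiv preprint (2021).

[5] L. Erdős, B. Schlein and H.-T. Yau, *Wegner estimate and level repulsion for Wigner random matrices*, Int. Math. Res. Not. (2010).

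[6] B. Farrell and R. Vershynin, *Smoothed analysis of symmetric random matrices with continuous distributions*, Proc. Amer. Math. Soc. 144 (2016).

[7] A. Ferber, V. Jain, K. Luh and W. Samotij, *On the counting problem in inverse Littlewood–Offord theory*, J. Lond. Math. Soc. 103 (2021).

[8] S. Goreinov and E. Tyrtyshnikov, *The maximal-volume concept in approximation by low-rank matrices*, Contemp. Math. 280 (2001).

[9] V. Jain, A. Sah and M. Sawhney, *On the smoothed analysis of the smallest singular value with discrete noise*, arXiv:2009.01699.

[10] H. Liang, K. Yu and T. Yu, *Exponential singularity and rank bounds for random symmetric matrices*, arXiv:2610.39424.

[11] H. Nguyen, *On the least singular value of random symmetric matrices*, Electron. J. Probab. 17 (2012).

[12] H. Nguyen, T. Tao and V. Vu, *Random matrices: tail bounds for gaps between eigenvalues*, Probab. Theory Related Fields 167 (2017).

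[13] H. Nguyen and V. Vu, *Optimal inverse Littlewood–Offord theorems*, Adv. Math. 226 (2011).

[14] OpenAI, *The sharp exponential rate of singularity for symmetric Bernoulli matrices*, preprint, github.com/openai/math (2026).

[15] M. Rudelson and R. Vershynin, *Hanson–Wright inequality and sub-gaussian concentration*, Electron. Commun. Probab. 18 (2013).

[16] T. Tao and V. Vu, *Random matrices: the circular law*, Commun. Contemp. Math. 10 (2008).

[17] T. Tao and V. Vu, *Smooth analysis of the condition number and the least singular value*, Math. Comp. 79 (2010).

[18] R. Vershynin, *Invertibility of symmetric random matrices*, Random Structures Algorithms 44 (2014).
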